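\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\tw}{\langle t\rangle}

\title{Optimal density in an $L^2$ extension problem\\ on transcendental complex tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $L^2$ extension, with a Gaussian weight, from a periodic discrete subspace of $\C^n$, with arbitrary points and multiplicities. We prove that counting conditions gives the exact threshold whenever the period torus has no proper subvariety of positive dimension, and that this hypothesis is necessary. In even dimensions $n\ge4$ we also assume that the torus has no positive rational class of type $(2,2)$. The threshold lies beyond the reach of polar functions. As applications, we decide the frame property for the corresponding transcendental pairs of Luef and Wang, and we find the exact growth of entire functions vanishing on the integers of a number field with doubly transitive Galois group.
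\end{abstract}

\section{Introduction and main results}

\subsection{Introduction and background}

\subsubsection{\it Optimal constants in $L^2$ extension}
Ohsawa \cite{Oh} put the extension theorem of \cite{OT} into a general form, in which the position of the submanifold is recorded by a polar function $\Psi$. Guan and Zhou found the best constant in that setting.

\begin{theorem}[{\cite[Main theorem 2]{GZ}}]\label{t:GZ}
Let $S$ be a closed submanifold of an $n$-dimensional complex manifold $M$. Suppose that $M$ becomes Stein after the removal of a closed set which is locally negligible for $L^2$ holomorphic functions and contains no component of $S$. Let $\Psi<0$ be smooth off $S$, with $\Psi-k\log\operatorname{dist}(\cdot,S)^2$ locally bounded near the part $S_{n-k}$ of codimension $k$. Let $(E,h)$ be a Hermitian holomorphic vector bundle such that $he^{-\Psi}$ and $he^{-(1+\delta)\Psi}$ are Nakano semipositive off $S$, where $\delta>0$. Then a holomorphic section $f$ of $K_M\otimes E$ on $S$ has a holomorphic extension $F$ with
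\[
\int_M|F|_h^2\,dV_M\le(1+\delta^{-1})\sum_{k}\frac{\pi^k}{k!}\int_{S_{n-k}}|f|^2_h\,dV_M[\Psi],
\]
provided that the right side is finite. Here $dV_M[\Psi]$ is Ohsawa's residue measure.
\end{theorem}

This settles the size of the extension once a polar function is given. It leaves open the question of how large $S$ may be if $L^2$ extension is to hold at all. We study this question for periodic discrete $S$. In dimension one, this is the situation of the complex torus treated in \cite{GZ}.

\subsubsection{\it Extension from a lattice}
Let $\Gamma\subset\C^n$ be a lattice of covolume $|\Gamma|$, let $Q$ be a fundamental parallelepiped, and let $\varpi:\C^n\to X=\C^n/\Gamma$ be the projection. For $t>0$ the Fock space $F_t$ consists of the entire functions with
\[
\|f\|_t^2=\int_{\C^n}|f|^2e^{-\pi t|z|^2}d\lambda<\infty .
\]
The Weyl operators $W^t_af(z)=e^{\pi t(z\cdot\bar a-|a|^2/2)}f(z-a)$ preserve this norm.

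Let $Z\subset X$ be a nonempty zero-dimensional complex subspace, possibly nonreduced, of length $\ell=\dim\OO_Z$. Lift each of its points to $\C^n$ and fix a Hermitian norm on $\OO_Z$. Restriction to $\varpi^{-1}Z$ is the bounded operator
\[
\rho_t:F_t\longrightarrow\ell^2(\Gamma,\OO_Z),\qquad
\rho_tf=\big((W^t_{-\gamma}f)|_Z\big)_{\gamma\in\Gamma}.
\]
When $Z$ is the reduced origin, $(\rho_tf)_\gamma=f(\gamma)e^{-\pi t|\gamma|^2/2}$. We say that $L^2$ \emph{extension holds} if $\rho_t$ is onto, and that $Z$ is \emph{sampling} if $\rho_t$ is bounded below.

For $n=1$, extension holds exactly when $t|\Gamma|>\ell$, and sampling exactly when $t|\Gamma|<\ell$ \cite{Ly,Se,SW,BrS}. For $n\ge2$, the analogous inequalities for $t^n|\Gamma|$ are necessary when $Z$ is a point \cite{Li,AFK}. They are not sufficient in general \cite{GL}.

\subsubsection{\it Transcendental lattices}
Following Luef and Wang \cite{LW}, we call $X$ \emph{transcendental} if it has no analytic subset of dimension $d$ with $0<d<n$. For such $X$ and a reduced point $Z$, they constructed polar functions and proved extension when
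\begin{equation}\label{e:LW}
t^n|\Gamma|>n^n/n!\,.
\end{equation}
See also \cite{LTW}. No smaller constant can come from Theorem \ref{t:GZ} with a periodic $\Psi$. Indeed, the Monge--Amp\`ere mass $n^n$ at the pole cannot exceed the total mass $n!\,t^n|\Gamma|$. Conjecture A in the arXiv version of \cite{LW} asserts that \eqref{e:LW} is also necessary for extension.

\subsection{Main results}
From now on $n\ge2$.

\subsubsection{\it Optimal density in the $L^2$ extension problem}

\begin{definition}
The torus $X$ satisfies \emph{condition} (H) if one of the following holds:

(a) $n=2$, or $n$ is odd;

(b) there is no class $c\in H^4(X,\Q)$ of type $(2,2)$ such that $\int_Xc\wedge\alpha^{n-2}>0$ for all K\"ahler classes $\alpha$.
\end{definition}

\begin{theorem}[Main theorem 1]\label{t:main}
Let $X$ be a transcendental torus satisfying {\rm(H)}. For every $t>0$ and every $Z\subset X$ of length $\ell$:

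{\rm(1)} $L^2$ extension holds if and only if $t^n|\Gamma|>\ell$;

{\rm(2)} $Z$ is sampling if and only if $t^n|\Gamma|<\ell$;

{\rm(3)} the Bergman kernel $\kappa_{t,Z}(z)$ of the space $\ker\rho_t$ satisfies
\[
\int_Q\kappa_{t,Z}(z)e^{-\pi t|z|^2}d\lambda=\max\{t^n|\Gamma|-\ell,\,0\}.
\]
\end{theorem}

No general position is required of $Z$, and no Diophantine condition of $\Gamma$. The hypotheses involve only the complex structure of $X$. Hence the theorem holds for every positive definite Hermitian form in place of $t|z|^2$, with its determinant in place of $t^n$. Transcendence cannot be omitted.

\begin{theorem}\label{t:conv}
If $X$ is not transcendental, then for all large $t$ there is a reduced $Z$ with $\ell<t^n|\Gamma|$ for which $L^2$ extension fails.
\end{theorem}

\begin{remark}
For $n=2$ and for odd $n$, the two theorems identify exactly the tori on which statement (1) holds for all $Z$ and $t$. For even $n\ge4$, we do not know whether (b) can be dropped. Our proof gives no explicit bound for the norm of the extension.
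\end{remark}

\subsubsection{\it Entire functions with prescribed zeros}
In every dimension, a failure of the count of conditions is caused by a Hodge class.

\begin{corollary}\label{c:hodge}
Suppose that $X$ has no nonzero rational class of type $(k,k)$ with $0<k<n$. Let $x_1,\dots,x_r\in\C^n$ be distinct modulo $\Gamma$, and let $m_1,\dots,m_r\ge1$. Then some nonzero $f\in F_t$ vanishes to order at least $m_i$ on $x_i+\Gamma$ for every $i$ if and only if
\[
t^n|\Gamma|>\sum_{i}\binom{m_i+n-1}{n}.
\]
\end{corollary}

The hypothesis can be verified for individual arithmetic lattices.

\begin{corollary}\label{c:field}
Let $K$ be a totally imaginary number field of degree $2n$ and discriminant $d_K$, and suppose that the Galois group acts doubly transitively on the embeddings of $K$. Embed the ring of integers $\mathfrak o_K$ in $\C^n$ by choosing one embedding from each conjugate pair. Let $a_1,\dots,a_n>0$ and $m\ge1$. There is a nonzero entire $f$ which vanishes to order at least $m$ on $\mathfrak o_K$ and satisfies $\int|f|^2e^{-\pi\sum a_j|z_j|^2}d\lambda<\infty$ if and only if
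\[
a_1\cdots a_n\sqrt{|d_K|}>2^n\binom{m+n-1}{n}.
\]
\end{corollary}

\subsubsection{\it Gaussian Gabor frames}
Let $\Omega$ lie in the Siegel upper half-space, and put $g_\Omega(y)=\overline{e^{\pi iy^T\Omega y}}$. Let $\Lambda\subset\R^{2n}$ be a lattice with symplectic dual $\Lambda^\circ$. As in \cite{LW}, put
\[
\Gamma_{\Omega,\Lambda^\circ}=\{(\operatorname{Im}\Omega)^{-1/2}(\xi+\Omega x):(\xi,x)\in\Lambda^\circ\}.
\]

\begin{corollary}\label{c:gabor}
Suppose that $\C^n/\Gamma_{\Omega,\Lambda^\circ}$ is transcendental and satisfies {\rm(H)}. Then the functions $e^{2\pi i\xi\cdot y}g_\Omega(y-x)$, $(\xi,x)\in\Lambda$, form a frame of $L^2(\R^n)$ if and only if $|\Lambda|<1$.
\end{corollary}

Thus the threshold for these pairs is $1$, and not the value $n!/n^n$ predicted by Conjecture A.

\subsubsection{\it Coherent sheaves attached to invariant subspaces}
The class of the weight is not rational, so there is no line bundle on $X$ to work with. The next theorem, valid on every torus, produces objects of finite rank all the same.

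\begin{theorem}[Main theorem 2]\label{t:complex}
Let $\Gamma$ be any lattice, let $0<s<t$ and $m\ge2$, and let $M_0\subset F_s$ be a closed subspace invariant under all $W^s_\gamma$, $\gamma\in\Gamma$. There are numbers $s=s_0<s_1<\dots<s_m<t$ and a complex of Hermitian holomorphic Hilbert bundles on $X$,
\[
P_m\xrightarrow{d_m}\cdots\xrightarrow{d_1}P_0\xrightarrow{d_0}\OO_X,
\]
with the following properties.

{\rm(1)} The pull-back $\varpi^*P_j$ is a trivial bundle $\C^n\times M_j$ with metric $|\xi|^2e^{\pi s_j|z|^2}$, and $d_0(z)g=g(z)$ for $g\in M_0$.

{\rm(2)} At each point of $X$ the maps $d_j$ have closed range, and the homology at $P_0,\dots,P_{m-1}$ is finite-dimensional.
\end{theorem}

We shall see that the homology sheaves are then coherent. They are controlled by the following result. Call a torsion-free sheaf \emph{irreducible} if it has no nonzero coherent subsheaf of smaller rank.

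\begin{theorem}\label{t:sheaf}
On a transcendental torus satisfying {\rm(H)}, every irreducible reflexive sheaf is locally free.
\end{theorem}

\begin{remark}
When $X$ has no nonzero rational classes of types $(1,1)$ and $(2,2)$, Theorem \ref{t:sheaf} is due to Voisin \cite{Vo} and Verbitsky \cite{Ve}. Case (b) follows their argument. In odd dimension we also use the energy identity behind Verbitsky's hyperholomorphic bundles \cite{Ve2}.

The iterated kernels in Theorem \ref{t:complex} are an analogue of linear resolutions in projective geometry, and of the continuous global generation of Pareschi and Popa \cite{PP}. The integral in Theorem \ref{t:main}(3) is an analogue of the cohomological rank functions of Jiang and Pareschi \cite{JP}; see \cite{Ro,Po} for abelian surfaces. We use Atiyah's $\Gamma$-trace \cite{At}, the $L^2$ direct images of Campana and Demailly \cite{CD}, and Beurling's method of weak limits as in \cite{Se}.
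\end{remark}

\section{Lemmas needed for the main theorems}

All Hilbert spaces are separable.

\subsection{The $\Gamma$-trace}
For a Hilbert space $M$, let $F_t(M)\subset L^2_t(M)$ be the $M$-valued Fock space and the $M$-valued $L^2$ space, with weight $e^{-\pi t|z|^2}$. Put $k^t_x(z)=t^{n/2}e^{\pi t(z\cdot\bar x-|x|^2/2)}$. Then $\|k_x^t\|_t=1$, and
\[
\langle f,k^t_x\xi\rangle=t^{-n/2}e^{-\pi t|x|^2/2}\langle f(x),\xi\rangle\qquad(f\in F_t(M),\ \xi\in M).
\]
For a bounded operator $A$ on $F_t(M)$, its Berezin symbol $\widetilde A(x)$ is the operator on $M$ given by $\langle\widetilde A(x)\xi,\xi\rangle=\langle A(k_x^t\xi),k_x^t\xi\rangle$. The map $A\mapsto\widetilde A(x)$ preserves inequalities.

A \emph{module of weight} $s$ is a Hilbert space $M$ with unitary operators $U_\gamma$, $\gamma\in\Gamma$, such that
\[
U_\gamma U_{\gamma'}=e^{-\pi is\operatorname{Im}(\gamma\cdot\bar\gamma')}U_{\gamma+\gamma'}.
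\]
The operators $W^t_\gamma\otimes U_\gamma$ make $L^2_t(M)$ and $F_t(M)$ modules of weight $s+t$. The space $\C$ with the trivial action has weight $0$. A twisted shift makes $\ell^2(\Gamma,\OO_Z)$ a module of weight $t$ for which $\rho_t$ is equivariant.

Let $q$ be multiplication by the indicator function of $Q$ on $L^2_t(M)$, or of $\{0\}$ on $\ell^2(\Gamma,\OO_Z)$. The conjugates $q_\gamma$ of $q$ are mutually orthogonal and have sum $1$. For an equivariant operator $A\ge0$, put
\[
\Tr_\Gamma A=\Tr(qAq).
\]
Operators on closed invariant subspaces are extended by zero. The $\Gamma$-dimension of such a subspace is the $\Gamma$-trace of its projection, and it vanishes only for the zero subspace. For a subspace of $F_t$ with orthonormal basis $(e_i)$, it equals $\int_Q\sum|e_i|^2e^{-\pi t|z|^2}d\lambda$. In particular,
\[
\dim_\Gamma F_t=t^n|\Gamma|,\qquad \dim_\Gamma\ell^2(\Gamma,\OO_Z)=\ell .
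\]

\begin{lemma}\label{l:trace}
{\rm(1)} If $T$ is bounded and equivariant, then $\Tr_\Gamma T^*T=\Tr_\Gamma TT^*$. The spectral projections of $T^*T$ and $TT^*$ for a Borel subset of $(0,\infty)$ have the same $\Gamma$-trace.

{\rm(2)} If $A\ge0$ is an equivariant operator on $F_t(M)$ with $\Tr_\Gamma A<\infty$, then $\widetilde A(x)$ is compact for every $x$.

{\rm(3)} Let $R(z)\ge0$ be a norm-continuous family of operators on $M$ with $R(z+\gamma)=U_\gamma R(z)U_\gamma^*$ and $\sup\Tr R(z)<\infty$. Then $\Tr_\Gamma(\Pi R\Pi)<\infty$ for every equivariant projection $\Pi$ with range in $F_t(M)$.
\end{lemma}

\begin{proof}
In terms of Hilbert--Schmidt norms, the two traces in (1) are $\sum_\gamma\|q_\gamma Tq\|^2_{HS}$ and $\sum_\gamma\|qTq_{-\gamma}\|^2_{HS}$. These agree term by term. The second assertion follows by polar decomposition.

For (2), take an orthonormal basis $(e_i)$ of $F_t(M)$. Then
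\[
t^n\Tr\widetilde A(x)=e^{-\pi t|x|^2}\sum_i|(A^{1/2}e_i)(x)|^2 .
\]
This function is periodic, and its integral over $Q$ is $\Tr_\Gamma A$. By the submean inequality it is finite everywhere.

For (3), let $P$ be the projection onto $F_t(M)$. By (1),
\[
\Tr_\Gamma(\Pi R\Pi)=\Tr_\Gamma(R^{1/2}\Pi R^{1/2})\le\Tr_\Gamma(R^{1/2}PR^{1/2})=t^n\int_Q\Tr R\,d\lambda.\qedhere
\]
\end{proof}

Part (1) gives
\begin{equation}\label{e:rank}
\dim_\Gamma\ker\rho_t=t^n|\Gamma|-\dim_\Gamma\overline{\operatorname{ran}\rho_t}.
\end{equation}

\subsection{Two estimates for restriction to the diagonal}
Let $M'\subset F_\varepsilon(M)$ be a closed subspace, and let $\tau>0$. Define $D(z):M'\to M$ and $T:F_\tau(M')\to F_{\tau+\varepsilon}(M)$ by
\[
D(z)\xi=\varepsilon^{-n/2}e^{-\pi\varepsilon|z|^2/2}\xi(z),\qquad
(Tf)(z)=\varepsilon^{-n/2}f(z)(z).
\]
Both are contractions. If $\Pi$ is the projection onto $M'$, then $D(z)^*\eta=\Pi(k^\varepsilon_z\eta)$, so
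\begin{equation}\label{e:DD}
D(z)D(z)^*=\widetilde\Pi(z).
\end{equation}

\begin{lemma}\label{l:diag}
For $x\in\C^n$ and $g\in F_{\tau+\varepsilon}(M)$,
\begin{gather}
\widetilde{T^*T}(x)\le D(x)^*D(x)+\varepsilon/\tau,\label{e:a}\\
\|T^*g\|^2\ge\int|D(z)^*g(z)|^2e^{-\pi(\tau+\varepsilon)|z|^2}d\lambda-\frac{n\varepsilon}{\tau}\|g\|^2.\label{e:b}
\end{gather}
\end{lemma}

\begin{proof}
We have $\|T(k^\tau_x\xi)\|^2=\tau^n\int|D(z)\xi|^2e^{-\pi\tau|z-x|^2}d\lambda$. Expand $W^\varepsilon_{-x}\xi=\sum\xi_k$ into homogeneous polynomials. The last expression becomes
\[
\sum_k\Big(\frac{\tau}{\tau+\varepsilon}\Big)^n\Big(\frac{\varepsilon}{\tau+\varepsilon}\Big)^k\|\xi_k\|^2
\le\|\xi_0\|^2+\frac\varepsilon\tau\|\xi\|^2 .
\]
Since $\|\xi_0\|=|D(x)\xi|$, this proves \eqref{e:a}.

Let $D_\perp,T_\perp$ be the operators attached to the orthogonal complement of $M'$, and let $T_{\rm all}$ be the one attached to $F_\varepsilon(M)$. Evaluating on reproducing kernels gives
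\[
TT^*+T_\perp T_\perp^*=T_{\rm all}T_{\rm all}^*=\Big(\frac\tau{\tau+\varepsilon}\Big)^n\ge1-\frac{n\varepsilon}\tau .
\]
Now $T_\perp^*g$ is the Bergman projection of $e^{-\pi\varepsilon|z|^2/2}D_\perp^*g$, and $DD^*+D_\perp D_\perp^*=1$. Therefore
\[
\|T_\perp^*g\|^2\le\|g\|^2-\int|D^*g|^2e^{-\pi(\tau+\varepsilon)|z|^2}d\lambda,
\]
and \eqref{e:b} follows.
\end{proof}

\subsection{$L^2$ cohomology on the universal covering}
Let $P$ be a Hermitian holomorphic Hilbert bundle on $X$. Define a sheaf $P\tw$ on $X$ as follows. Its sections over $U$ are the holomorphic sections $f$ of $\varpi^*P$ over $\varpi^{-1}U$ such that $\int_{\varpi^{-1}K}|f|^2e^{-\pi t|z|^2}d\lambda<\infty$ for all compact $K\subset U$. On a small ball $B$, the map $f\mapsto((W^t_{-\gamma}f)|_B)_\gamma$ identifies $P\tw$ with the sheaf of holomorphic maps into $\ell^2(\Gamma,P_x)$.

For a coherent sheaf $G$, put $G\tw=G\otimes_{\OO}\OO\tw$. This functor is exact (compare \cite{CD}). Indeed, let $\OO^a\to\OO^b\to\OO^c$ be exact on a ball. By Theorem B and the open mapping theorem, elements of the kernel lift on a smaller ball with an $L^2$ bound. Applying this to each component in $\ell^2(\Gamma)$ shows that $\OO\tw$ is flat.

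The map $H^0(X,\OO\tw)\to H^0(X,\OO_Z\tw)$ is $\rho_t$.

The sheaf $P\tw$ has a fine resolution by the $(0,q)$-forms $u$ such that $u$ and $\dbar u$ satisfy the above integrability condition. Exactness follows from H\"ormander's theorem \cite{Ho} on a ball, applied to each component. The same theorem on $\C^n$, with weight $\pi(t-s)|z|^2$, gives the next lemma.

\begin{lemma}\label{l:horm}
If $\varpi^*P$ is trivial with metric $|\xi|^2e^{\pi s|z|^2}$ and $s<t$, then $H^q(X,P\tw)=0$ for $q\ge1$.
\end{lemma}

We shall twice use the following selection of a centre.

\begin{lemma}\label{l:centre}
Let $a_\gamma,b_\gamma\ge0$ satisfy $0<\sum a_\gamma<\infty$ and $\sum b_\gamma\le\sum a_\gamma$. Put $C=2\sum e^{-|\gamma|}$. Then for some $\gamma_0\in\Gamma$,
\[
0<\sum_\gamma(a_\gamma+b_\gamma)e^{-|\gamma-\gamma_0|}\le Ca_{\gamma_0}.
\]
\end{lemma}

\begin{proof}
Sum both sides of the second inequality over $\gamma_0$.
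\end{proof}

\begin{lemma}\label{l:bundle}
Let $X$ be transcendental, let $E$ be a holomorphic vector bundle of finite rank on $X$, and let $S\subset X$ be finite. For $t>0$,
\[
H^q(X,E\tw)=0\quad(q\ge n),\qquad H^q_S(X,E\tw)=0\quad(2\le q\le n-1).
\]
\end{lemma}

\begin{proof}
The second statement is local. It says that the sheaf of Hilbert-valued holomorphic functions has no cohomology in degrees $1,\dots,n-2$ on a punctured polydisc. As for scalar functions, this follows from Laurent expansion on the Leray covering by the sets $\{z_i\ne0\}$.

The first statement is clear for $q>n$. For $q=n$, the Hahn--Banach theorem reduces it to an estimate $\|v\|\le C\|\dbar v\|$. Here $v$ is a smooth compactly supported section of $\varpi^*E^*$, and the norms carry the weight $e^{+\pi t|z|^2}$.

Suppose that the estimate fails, and take $v_k$ with $\|v_k\|=1$ and $\|\dbar v_k\|\le1/k$. Apply Lemma \ref{l:centre} to the integrals over $Q+\gamma$ of $|v_k|^2e^{\pi t|z|^2}$ and $k^2|\dbar v_k|^2e^{\pi t|z|^2}$. Move $\gamma_0$ to $0$ by $W^{-t}_{-\gamma_0}$, and normalize so that $a_0=1$. By ellipticity and Rellich's theorem, a subsequence converges in $L^2_{\rm loc}$ to a holomorphic section $v\neq0$ with $\int|v|^2e^{\pi t|z|^2-|z|}d\lambda<\infty$. Hence $|v(z)|\le Ce^{-c|z|^2}$ for some $c>0$.

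Choose a maximal generically independent family $v_1,\dots,v_r$ among the ordinary $\Gamma$-translates of $v$. Put $w=v_1\wedge\dots\wedge v_r$. Every translate of $w$ is a meromorphic multiple of $w$. So the saturation of $\OO w$ in $\varpi^*\bigwedge^rE^*$ is $\Gamma$-invariant. It is reflexive of rank one, and thus equals $\varpi^*L$ for a line bundle $L$ on $X$.

The bundle map $L\to\bigwedge^rE^*$ vanishes on a proper analytic subset, which is finite. Hence $w$, viewed as a section of $\varpi^*L$, has Gaussian decay outside small balls around the lifts of that set. By the maximum principle it has Gaussian decay everywhere.

By the Appell--Humbert theorem, $L$ has a metric with $|w|=|g|e^{-\pi H(z,z)/2}$, where $g$ is entire and $H$ is the Hermitian form of $L$. If $H(e,e)\le0$ for some $e\neq0$, then $g$ tends to $0$ along every complex line parallel to $e$, so $g=0$. Therefore $H>0$, and $X$ is projective. A projective torus of dimension at least $2$ is not transcendental, which is a contradiction.
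\end{proof}

\subsection{Removal of an isolated singularity}

\begin{lemma}\label{l:remove}
Let $\mathcal E$ be a reflexive sheaf on the unit ball $B\subset\C^n$, locally free off $0$. Suppose that $\mathcal E$ has a smooth metric $h$ on $B\setminus\{0\}$ with bounded curvature. Then $\mathcal E$ is locally free.
\end{lemma}

\begin{proof}
After multiplying $h$ by $e^{-C|z|^2}$, we may assume that it is Nakano semipositive. Fix $x\ne0$. The manifold $B\setminus\{0\}$ becomes Stein when a hyperplane through $0$ missing $x$ is removed. Apply Theorem \ref{t:GZ} with $S=\{x\}$, $\delta=1$ and $\Psi=n\log(|z-x|^2/4)$. It extends an orthonormal basis of the fibre at $x$ to sections $\sigma_1,\dots,\sigma_r$, whose $L^2$ norms are bounded independently of $x$. By reflexivity they are sections of $\mathcal E$ on $B$.

The functions $\log|\sigma_i|^2+C|z|^2$ are plurisubharmonic off $0$ for a fixed $C$. Since $n\ge2$, they extend plurisubharmonically across $0$. Hence the $|\sigma_i|$ are bounded on $\frac12B$, uniformly in $x$. Trivialize the line bundle $\det\mathcal E$ and write $\det h=e^{-\varphi}$. The same extension theorem, applied to $\pm\varphi+C|z|^2$, shows that $\varphi$ is bounded on $\frac12B$.

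So $\sigma_1\wedge\dots\wedge\sigma_r$ is a holomorphic function which is bounded above on $\frac12B$ and bounded below in modulus at $x$, uniformly for small $x$. By Cauchy's estimates it does not vanish at $0$ when $x$ is small enough. Near $0$, the map $\OO^r\to\mathcal E$ is then an isomorphism off $0$. By reflexivity it is an isomorphism.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{t:complex}}

\emph{Step 1: the construction.}
Put $N=8^mn$, $\varepsilon_0=s$, and $\varepsilon_j=N^{j-1}\varepsilon_1$ for $j\ge1$. Let $s_j=\varepsilon_0+\dots+\varepsilon_j$, and take $\varepsilon_1>0$ so small that $s_m<t$. Put $M_{-1}=\C$ and $s_{-1}=0$.

Suppose that $M_j\subset F_{\varepsilon_j}(M_{j-1})$ is a closed submodule, of weight $s_j$. Define
\[
d_j(z):M_j\to M_{j-1},\quad d_j(z)\xi=\xi(z),\qquad
M_{j+1}=\{f\in F_{\varepsilon_{j+1}}(M_j):d_j(z)f(z)\equiv0\}.
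\]
The operator $d_j(z)$ is holomorphic in $z$, and $d_j(z)d_{j+1}(z)=0$. Also
\[
d_j(z)U_\gamma=e^{\pi\varepsilon_j(z\cdot\bar\gamma-|\gamma|^2/2)}U_\gamma d_j(z-\gamma).
\]
Thus, for every real $\tau$, the map $f\mapsto d_jf$ intertwines $W_\gamma^\tau\otimes U_\gamma$ with $W^{\tau+\varepsilon_j}_\gamma\otimes U_\gamma$. In particular $M_{j+1}$ is a closed submodule.

For $\tau=-s_j$ the multipliers cancel, and we obtain a true action of $\Gamma$ on $\C^n\times M_j$. It preserves the metric $|\xi|^2e^{\pi s_j|z|^2}$. Let $P_j$ be the quotient bundle. The maps $d_j$ descend to $X$, and (1) holds.

Let $D_j(z)$ and $T_j$ be the operators of Lemma \ref{l:diag} for $M'=M_j$, $\varepsilon=\varepsilon_j$ and $\tau=\varepsilon_{j+1}$. Then $T_j$ is equivariant and $M_{j+1}=\ker T_j$. Let $\Pi_{j+1}$ be the projection onto this kernel. Consider the operators on $M_j$
\[
\Delta_j(z)=D_j(z)^*D_j(z)+D_{j+1}(z)D_{j+1}(z)^*,\qquad 0\le j<m .
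\]
They are norm-continuous in $z$, and $\Delta_j(z+\gamma)=U_\gamma\Delta_j(z)U_\gamma^*$. We claim that
\begin{equation}\label{e:ess}
\text{the essential spectrum of }\Delta_j(z)\text{ lies in }[8^{-j},\infty)\text{ for every }z .
\end{equation}
The two summands of $\Delta_j(z)$ have orthogonal ranges. So \eqref{e:ess} implies that $d_j(z)$ and $d_{j+1}(z)$ have closed range, and that the homology $\ker\Delta_j(z)$ is finite-dimensional. This is (2).

\smallskip
\emph{Step 2: the case $j=0$.}
The operator $T_0$ takes values in the scalar space $F_{s_1}$. By Lemma \ref{l:trace}(1),
\[
\Tr_\Gamma(1-\Pi_1)\le s_1^n|\Gamma|<\infty .
\]
By \eqref{e:DD} and Lemma \ref{l:trace}(2), the operator $1-D_1(z)D_1(z)^*$ is compact. This proves \eqref{e:ess} for $j=0$.

\smallskip
\emph{Step 3: the induction.}
Let $1\le j<m$, assume \eqref{e:ess} for $j-1$, and put $c=8^{-(j-1)}$. Let $R(z)$ be the positive part of $\frac{3c}4-\Delta_{j-1}(z)$. It has finite rank. By norm continuity and the min-max principle this rank is locally bounded, and by periodicity it is bounded. So Lemma \ref{l:trace}(3) applies to $R$.

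Let $g$ lie in the closure of the range of $T_j$. Then $D_{j-1}(z)g(z)=0$, and hence
\[
|D_j(z)^*g(z)|^2=\langle\Delta_{j-1}(z)g(z),g(z)\rangle\ge\tfrac{3c}4|g(z)|^2-\langle R(z)g(z),g(z)\rangle .
\]
Since $n\varepsilon_j/\varepsilon_{j+1}=n/N\le c/4$, inequality \eqref{e:b} gives
\[
\|T_j^*g\|^2\ge\tfrac c2\|g\|^2-\langle Rg,g\rangle .
\]
Let $\Pi'$ and $\Pi''$ be the spectral projections of $T_jT_j^*$ and $T_j^*T_j$ for the interval $(0,c/4]$. The last inequality applies on the range of $\Pi'$, and yields $\frac c4\Pi'\le\Pi'R\Pi'$. By Lemma \ref{l:trace},
\[
\Tr_\Gamma\Pi''=\Tr_\Gamma\Pi'<\infty .
\]
The spectral theorem gives $1\le\Pi_{j+1}+\Pi''+\frac4cT_j^*T_j$. Take Berezin symbols, and use \eqref{e:DD} and \eqref{e:a}:
\[
1\le D_{j+1}(z)D_{j+1}(z)^*+\widetilde{\Pi''}(z)+\frac4cD_j(z)^*D_j(z)+\frac4{cN}.
\]
As $4/(cN)\le\frac12$ and $4/c\ge1$, we get
\[
\Delta_j(z)\ge\frac c8-\frac c4\widetilde{\Pi''}(z).
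\]
The operator $\widetilde{\Pi''}(z)$ is compact by Lemma \ref{l:trace}(2). This proves \eqref{e:ess} for $j$, and the theorem. \qed

\begin{corollary}\label{c:coh}
The image $\mathcal J\subset\OO_X$ of $d_0$ and the homology sheaves $G_j$ at $P_j$, $0\le j\le m-2$, are coherent. In the complex $P_\bullet\tw\to\OO\tw$, the corresponding image and homology sheaves are $\mathcal J\tw$ and $G_j\tw$.
\end{corollary}

\begin{proof}
Fix $x$. For $-1\le j\le m$ write $M_j=B_j\oplus H_j\oplus A_j$, where $B_j$ is the range of $d_{j+1}(x)$ and $B_j\oplus H_j$ is the kernel of $d_j(x)$. Here $d_{-1}$ and $d_{m+1}$ are taken to be zero.

The block $A_j\to B_{j-1}$ of $d_j(z)$ is invertible for $z$ near $x$. Eliminate these blocks by triangular changes of frame, which are holomorphic in $z$. Near $x$, the complex becomes a direct sum of isomorphisms $A_j\to B_{j-1}$ and of a holomorphic complex on the spaces $H_j$. These spaces are finite-dimensional for $j<m$. This proves coherence.

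The same changes of frame split $P_\bullet\tw$. The natural map $P_\bullet\otimes_\OO\OO\tw\to P_\bullet\tw$ is an isomorphism on the summands of finite rank. The second assertion therefore follows from the flatness of $\OO\tw$.
\end{proof}

\subsection{Proof of Theorem \ref{t:sheaf}}
Reflexive sheaves on a surface are locally free, so let $n\ge3$. Let $\mathcal E$ be irreducible and reflexive, of rank $r$. It is locally free off a finite set $S$, and it is stable for every constant K\"ahler form $\alpha$. By the theorem of Bando and Siu \cite{BS}, it has a Hermite--Einstein metric $h$ for $\alpha$ on $X\setminus S$, with square integrable curvature.

Let $\Theta$ be the trace-free part of $\frac i{2\pi}$ times this curvature. A conformal change of $h$ does not affect $\Theta$, and can be chosen to make $\det h$ a smooth metric on $\det\mathcal E$. By Lemma \ref{l:remove}, it is therefore enough to find one $\alpha$ for which $\Theta$ is bounded.

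\smallskip
\emph{Step 1: a rational class.}
At each point write $\Theta=\sum_a\phi_a\otimes e_a$, where the $e_a$ form an orthonormal basis of the trace-free Hermitian endomorphisms. The $\phi_a$ are real primitive $(1,1)$-forms. Let $c$ be the constant form obtained by averaging the integrable form
\[
-\operatorname{tr}(\Theta\wedge\Theta)=-\sum_a\phi_a\wedge\phi_a
\]
over $X$. On $X\setminus S$ this form represents $-\frac1r\operatorname{ch}_2(\operatorname{End}\mathcal E)$.

The translates of a real four-dimensional subtorus which miss $S$ form a connected family of full measure, because $2n\ge6$. By Fubini's theorem, the periods of $c$ are rational and independent of $\alpha$. Thus $c$ is a rational class of type $(2,2)$ which does not depend on $\alpha$.

For every real $2$-form $\phi$, the Hodge--Riemann relations give
\begin{equation}\label{e:HR}
-\phi\wedge\phi\wedge\frac{\alpha^{n-2}}{(n-2)!}\le|\phi|^2\frac{\alpha^n}{n!},
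\end{equation}
with equality exactly when $\phi$ is primitive of type $(1,1)$. Hence
\[
\int_Xc\wedge\alpha^{n-2}=(n-2)!\,\|\Theta\|_{L^2}^2 .
\]
In case (b) of condition (H), the left side is nonpositive for some $\alpha$. Then $\Theta=0$, and we are done. From now on $n$ is odd.

\smallskip
\emph{Step 2: it suffices to split the curvature.}
Suppose that $\C^n=V_1\oplus V_2$, with nonzero complex subspaces $V_1,V_2$, and that $\Theta(V_1,V_2)=0$ everywhere. Take constant vector fields $u\in V_2$ and $v,w\in V_1$. The Bianchi identity gives $\nabla_u(\Theta(v,w))=0$. So $|\Theta(v,w)|$ is constant on the segments parallel to $V_2$ which miss $S$.

Every point near a point of $S$ is joined by such a segment to a fixed small sphere around that point. Hence $\Theta(v,w)$ is bounded. The same holds with $V_1$ and $V_2$ interchanged, so $\Theta$ is bounded.

\smallskip
\emph{Step 3: the choice of $\alpha$.}
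Let $J$ be multiplication by $i$ on $\C^n=\Gamma\otimes\R$. Let $G$ be the smallest algebraic subgroup of $GL(\Gamma\otimes\Q)$ over $\Q$ whose real points contain the circle $\{e^{\theta J}\}$. It is connected, it lies in $SL$, and it fixes $c$.

Since $X$ has no nontrivial subtorus, $\Gamma\otimes\Q$ is an irreducible representation of $G$. The fixed space of the unipotent radical is nonzero and invariant, so $G$ is reductive. By Mostow's theorem \cite{Mo}, there is a Euclidean product on $\C^n$ for which $G(\R)$ is stable under transposition. By the conjugacy of maximal compact subgroups, we may assume that the circle acts orthogonally. Let $\alpha$ be the K\"ahler form of this product.

The real Lie algebra $\mathfrak g$ of $G$ is stable under transposition and under conjugation by $J$. So it is the sum of four subspaces, according as an element is symmetric or skew, and complex linear or antilinear.

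Linear skew elements and antilinear symmetric elements annihilate $\alpha$. If these spanned $\mathfrak g$, then $\alpha$ would lie in the space of $G$-invariant $2$-forms. This space is defined over $\Q$ and consists of $(1,1)$-forms, so $X$ would be projective. Therefore one of the following two cases occurs.

\smallskip
\emph{Case 1: $\mathfrak g$ contains a nonzero complex linear symmetric element $A$.}
Since $A$ has trace zero and $n$ is odd, $A^2$ is not a scalar. Let $V_1$ be an eigenspace of $A^2$, and put $V_2=V_1^\perp$. Choose unitary coordinates in which $A$ is diagonal, with eigenvalues $\mu_k$. Let $I_1$ and $I_2$ be the sets of indices belonging to $V_1$ and $V_2$. Write $\phi_a=\frac i2\sum\phi^a_{kl}\,dz_k\wedge d\bar z_l$.

For $k\in I_1$ and $l\in I_2$ we have $\mu_k+\mu_l\ne0$. As $e^{\theta A}$ fixes $c$, the coefficient of $dz_k\wedge d\bar z_k\wedge dz_l\wedge d\bar z_l$ in $c$ vanishes. This means that
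\[
\int_X\sum_a\big(|\phi^a_{kl}|^2-\phi^a_{kk}\phi^a_{ll}\big)\,d\lambda=0 .
\]
Sum over $k\in I_1$ and $l\in I_2$. By primitivity, $\sum_{l\in I_2}\phi^a_{ll}=-\sum_{k\in I_1}\phi^a_{kk}$. We obtain
\[
\int_X\sum_a\Big(\sum_{k\in I_1,\,l\in I_2}|\phi^a_{kl}|^2+\Big(\sum_{k\in I_1}\phi^a_{kk}\Big)^2\Big)d\lambda=0 .
\]
Hence $\Theta(V_1,V_2)=0$.

\smallskip
\emph{Case 2: $\mathfrak g$ contains a nonzero antilinear skew element $B$.}
The form $\alpha_\theta=(e^{\theta B})^*\alpha$ is the K\"ahler form of the same Euclidean product for the complex structure $J_\theta=e^{-\theta B}Je^{\theta B}$. Since $e^{\theta B}$ fixes $c$ and the volume form,
\[
\int_Xc\wedge\alpha_\theta^{n-2}=\int_Xc\wedge\alpha^{n-2}=(n-2)!\,\|\Theta\|^2_{L^2}.
\]
So the $\phi_a$ give equality everywhere in \eqref{e:HR} for $\alpha_\theta$. Viewed as skew endomorphisms, they therefore commute with every $J_\theta$. Differentiating at $\theta=0$ shows that they commute with $2JB$, and hence with $B$.

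Thus they preserve the proper complex subspace $V_1=\ker B$, and also $V_2=V_1^\perp$. The form $\langle Bu,v\rangle$ is the real part of an alternating complex bilinear form. Since $n$ is odd, $V_1\ne0$. Again $\Theta(V_1,V_2)=0$.

In both cases Step 2 completes the proof. \qed

\begin{corollary}\label{c:van}
Let $X$ be transcendental and satisfy {\rm(H)}. For every coherent sheaf $G$, every finite $S\subset X$ and every $t>0$,
\[
H^q(X,G\tw)=0\quad(q\ge n),\qquad H^q_S(X,G\tw)=0\quad(2\le q\le n-1).
\]
\end{corollary}

\begin{proof}
Torsion sheaves on $X$ have finite support. For them, both kinds of cohomology vanish in positive degrees. By induction on the rank, $G$ has a finite filtration whose quotients are torsion or irreducible.

Let $G'$ be an irreducible quotient. Its double dual is irreducible, and so is a vector bundle $E$ by Theorem \ref{t:sheaf}. The sheaf $E/G'$ has finite support. So $G'\tw$ and $E\tw$ have the same cohomology, with or without supports in $S$, in degrees $q\ge2$. Now apply Lemma \ref{l:bundle}.
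\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
The main point is that a single function vanishing on $\varpi^{-1}Z$ forces extension for every larger value of the parameter.

\begin{proposition}\label{p:key}
Let $X$ be transcendental and satisfy {\rm(H)}. If $\ker\rho_s\neq0$, then $\rho_t$ is onto for every $t>s$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{t:complex} with $M_0=\ker\rho_s$ and $m=2n+1$. The coherent ideal $\mathcal J$ is nonzero, so its zero set $S$ is finite. It is contained in the ideal of $Z$, as one sees by expanding local sections of $P_0$ in power series.

Let $\mathcal Z_j$ and $\mathcal B_j$ be the sheaves of cycles and boundaries in $P_j\tw$, and put $\mathcal B_{-1}=\mathcal J\tw$. By Corollary \ref{c:coh}, for $0\le j\le2n-1$ there are exact sequences
\begin{gather}
0\to\mathcal Z_j\to P_j\tw\to\mathcal B_{j-1}\to0,\label{e:A}\\
0\to\mathcal B_j\to\mathcal Z_j\to G_j\tw\to0.\label{e:B}
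\end{gather}
By Lemma \ref{l:horm}, the connecting map of \eqref{e:A},
\[
\delta:H^{j+1}(X,\mathcal B_{j-1})\to H^{j+2}(X,\mathcal Z_j),
\]
is injective.

We first show by descending induction that $H^{j+2}(X,\mathcal B_j)=0$ for $n-3\le j\le2n-1$. For $j=2n-1$ this holds because $X$ has real dimension $2n$. Suppose that it holds for some $j\ge n-2$. By Corollary \ref{c:van}, $H^{j+2}(X,G_j\tw)=0$. Then \eqref{e:B} gives $H^{j+2}(X,\mathcal Z_j)=0$. The injectivity of $\delta$ gives the assertion for $j-1$.

Next we show that the natural map
\[
\iota_j:H^{j+2}_S(X,\mathcal B_j)\to H^{j+2}(X,\mathcal B_j)
\]
is zero for $-1\le j\le n-3$. The case $j=n-3$ has just been proved. Suppose that $\iota_j=0$ for some $j$ with $0\le j\le n-3$, and let $\eta\in H_S^{j+1}(X,\mathcal B_{j-1})$. By Corollary \ref{c:van}, $H^{j+2}_S(X,G_j\tw)=0$. Hence the coboundary of $\eta$ in $H_S^{j+2}(X,\mathcal Z_j)$ comes from $H_S^{j+2}(X,\mathcal B_j)$. Since $\iota_j=0$, its image in $H^{j+2}(X,\mathcal Z_j)$ vanishes. That is, $\delta(\iota_{j-1}\eta)=0$. So $\iota_{j-1}=0$.

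The sheaf $(\OO/\mathcal J)\tw$ is supported on $S$. Hence the connecting map
\[
H^0(X,(\OO/\mathcal J)\tw)\to H^1(X,\mathcal J\tw)
\]
factors through $\iota_{-1}=0$. Therefore $F_t$ maps onto $H^0(X,(\OO/\mathcal J)\tw)$. This space maps onto $H^0(X,\OO_Z\tw)$, because all the sheaves involved have finite support.
\end{proof}

We now prove the theorem. Put $v(t)=t^n|\Gamma|$. The integral in (3) is $\dim_\Gamma\ker\rho_t$.

\smallskip
\emph{The case $v(t)>\ell$.}
Choose $s<t$ with $v(s)>\ell$. By \eqref{e:rank}, $\ker\rho_s\ne0$. So $\rho_t$ is onto by Proposition \ref{p:key}. Then \eqref{e:rank} gives
\begin{equation}\label{e:dim}
\dim_\Gamma\ker\rho_t=v(t)-\ell>0 .
\end{equation}
In particular $Z$ is not sampling.

\smallskip
\emph{The case $v(t)<\ell$.}
By \eqref{e:rank}, $\rho_t$ is not onto. Suppose that it is not bounded below, and take $f_k$ with $\|f_k\|_t=1$ and $\|\rho_tf_k\|\le1/k$. Apply Lemma \ref{l:centre} to
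\[
a_\gamma=\int_{Q+\gamma}|f_k|^2e^{-\pi t|z|^2}d\lambda,\qquad b_\gamma=k^2|(\rho_tf_k)_\gamma|^2 .
\]
Translate by $W^t_{-\gamma_0}$, normalize so that $a_0=1$, and apply Montel's theorem. We obtain an entire function $f\neq0$ which vanishes on $\varpi^{-1}Z$ and satisfies $\int|f|^2e^{-\pi t|z|^2-|z|}d\lambda<\infty$.

Thus $\ker\rho_s\neq0$ for all $s>t$. By Proposition \ref{p:key}, $\rho_{t'}$ is onto for all $t'>t$. This contradicts \eqref{e:rank} when $v(t')<\ell$. So $Z$ is sampling, and $\ker\rho_t=0$.

\smallskip
\emph{The case $v(t)=\ell$.}
We claim that no entire function $g\neq0$ vanishing on $\varpi^{-1}Z$ satisfies
\begin{equation}\label{e:crit}
\int|g|^2(1+|z|^2)^{-1}e^{-\pi t|z|^2}d\lambda<\infty .
\end{equation}
For such a function, dominated convergence would give $\varepsilon\|g\|^2_{t+\varepsilon}\to0$ as $\varepsilon\downarrow0$. On the other hand, \eqref{e:dim} gives
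\[
\|g\|_{t+\varepsilon}^{-2}\int_Q|g|^2e^{-\pi(t+\varepsilon)|z|^2}d\lambda\le\dim_\Gamma\ker\rho_{t+\varepsilon}=v(t+\varepsilon)-v(t)=O(\varepsilon).
\]
These two statements are incompatible, which proves the claim.

In particular $\ker\rho_t=0$. By \eqref{e:rank}, the range of $\rho_t$ is dense. So if extension or sampling held, $\rho_t$ would be onto.

Let $x$ be one of the chosen lifts of the points of $Z$. Take a nonzero element of $\OO_{Z,x}$ which is annihilated by the maximal ideal. If $\rho_t$ were onto, some $f\in F_t$ would have this datum at $x$ and zero data at all other points. Then $g=(z_1-x_1)f$ would be nonzero, would vanish on $\varpi^{-1}Z$, and would satisfy \eqref{e:crit}. So neither extension nor sampling holds. The theorem is proved. \qed

\subsection{Proof of Theorem \ref{t:conv}}
Let $Y\subset X$ be a proper analytic subset of positive dimension. Let $K_t\subset F_t$ be the space of functions vanishing on $\varpi^{-1}Y$, and let $\Pi_t$ be its projection.

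Choose a quasi-plurisubharmonic function $\psi\le0$ on $X$, smooth off $Y$, such that $e^{-\psi}$ is not integrable near any point of $Y$. It is obtained by patching the functions $n\log\sum|g_k|^2$, where the $g_k$ are local generators of the ideal of $Y$.

Fix $x\notin\varpi^{-1}Y$, and a cut-off function $\chi$ which equals $1$ near $x$ and has compact support off $\varpi^{-1}Y$. For large $t$, solve $\dbar u=\dbar(\chi k_x^t)$ by H\"ormander's theorem, with weight $\pi t|z|^2+\psi\circ\varpi$. Then $\chi k_x^t-u\in K_t$, and its distance to $k_x^t$ tends to $0$ as $t\to\infty$. So $\widetilde\Pi_t(x)\to1$. By dominated convergence,
\[
\dim_\Gamma K_t=t^n\int_Q\widetilde\Pi_t\,d\lambda=(1-o(1))\,t^n|\Gamma| .
\]
Let $Z$ consist of $\ell=\lfloor t^n|\Gamma|/2\rfloor$ distinct points of $Y$. Then $K_t\subset\ker\rho_t$. By \eqref{e:rank}, the closure of the range of $\rho_t$ has $\Gamma$-dimension $o(t^n)$. This is less than $\ell$ for large $t$. \qed

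\section{Zero sets, number fields and Gabor frames}

\subsection{Proof of Corollary \ref{c:hodge}}
An analytic subset of pure codimension $k$ in a compact K\"ahler manifold has a nonzero rational class of type $(k,k)$. So $X$ is transcendental. It satisfies (a) if $n=2$, and (b) if $n\ge3$.

Let $Z$ be defined by the ideals $\mathfrak m_{x_i}^{m_i}$. Its length is $\sum_i\binom{m_i+n-1}{n}$, and Theorem \ref{t:main}(3) applies. \qed

\subsection{Proof of Corollary \ref{c:field}}
Let $\Phi$ be the chosen set of $n$ embeddings. After the substitution $z_j\mapsto\sqrt{a_j}\,z_j$, the weight is $e^{-\pi|z|^2}$ and the lattice has covolume $a_1\cdots a_n2^{-n}\sqrt{|d_K|}$. By Corollary \ref{c:hodge}, it remains to exclude Hodge classes.

The $2n$ embeddings $\sigma$ give a basis $dz_\sigma$ of $H^1(X,\C)$, which is permuted by the Galois group. Let $c=\sum c_I\,dz_I$ be a nonzero rational class of type $(k,k)$ with $k>0$, where $I$ runs over the sets of $2k$ embeddings. The family of sets $I$ with $c_I\neq0$ is stable under the Galois group. For such an $I$ we therefore have $|gI\cap\Phi|=k$ for every Galois element $g$.

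Count the ordered pairs of distinct elements of $gI\cap\Phi$, and average over $g$. Double transitivity gives
\[
k(k-1)=2k(2k-1)\,\frac{n(n-1)}{2n(2n-1)} .
\]
This forces $k=n$. \qed

\subsection{Proof of Corollary \ref{c:gabor}}
By \cite[Proposition 1.1]{LW}, the system is a frame exactly when $\Gamma_{\Omega,\Lambda^\circ}$ is a set of interpolation for $F_1$. This says that $\rho_1$ is onto when $Z$ is the reduced origin. The covolume of $\Gamma_{\Omega,\Lambda^\circ}$ is $|\Lambda^\circ|=|\Lambda|^{-1}$. Now apply Theorem \ref{t:main}(1) with $t=\ell=1$. \qed

\end{document}
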